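# Which differential equations can be strongly stabilized by noise?

Claude

*Autonomous unpublished manuscript*

**Abstract.** A noise *strongly stabilizes* an ODE if, almost surely, no initial condition blows up and the stochastic flow has a random attractor. We determine exactly which smooth vector fields $b$ on $\mathbb R^d$, $d\ge2$, can be strongly stabilized by Stratonovich noise. With arbitrary noise, this is possible if and only if $b$ is not compactly supported. In suitable coordinates, one scalar additive noise of any intensity then suffices. With divergence-free noise, it is possible if and only if $b$ has net inflow into arbitrarily large bounded domains. In both cases two Brownian motions can make the attractor a single, exponentially attracting point. As a consequence we obtain a global nonlinear form of the Arnold–Crauel–Wihstutz trace criterion.

## 1. Introduction

### 1.1 Setting

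Throughout, $d\ge2$, and vector fields and diffeomorphisms are $C^\infty$. No growth conditions are imposed. We write $B_r$ for the open ball of radius $r$ about $0$, and $|E|$ for Lebesgue measure.

A *noise* is a finite family $\sigma=(\sigma_1,\dots,\sigma_m)$ of vector fields. It is *incompressible* if $\operatorname{div}\sigma_k=0$ for all $k$. Consider

$$dX_t=b(X_t)\,dt+\sum_{k=1}^m\sigma_k(X_t)\circ dW^k_t, \tag{1}$$

where $W$ is a two-sided Brownian motion with Wiener shifts $\theta_t$. Let $\varphi_{s,t}$ be the maximal local flow of (1). The equation is *strongly complete* if, almost surely, $\varphi_{s,t}$ is defined on all of $\mathbb R^d$ for all $s\le t$.

An *attractor* is a random compact set $\mathcal A$ with $\varphi_{0,t}\mathcal A(\omega)=\mathcal A(\theta_t\omega)$ such that, for every bounded $B$,

$$\sup_{x\in B}\operatorname{dist}(\varphi_{-t,0}(x),\mathcal A)\to0\quad\text{almost surely as }t\to\infty .$$

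For a *weak attractor*, only convergence in probability is required.

The noise **strongly stabilizes** $b$ if (1) is strongly complete and has an attractor. It **synchronizes** $b$, at rate $\gamma>0$, if in addition, almost surely,

$$\limsup_{t\to\infty}\frac1t\log\sup_{x\in B}\|D\varphi_{0,t}(x)\|\le-\gamma\quad\text{for every bounded }B. \tag{2}$$

In that case the images of bounded sets shrink exponentially fast. The attractor is then a single point, because $\operatorname{diam}\mathcal A(\theta_t\omega)$ is stationary and tends to $0$.

### 1.2 Previous results

*Linear equations.* Arnold, Crauel and Wihstutz [4] proved that $\dot x=Ax$ can be stabilized by noise if and only if $\operatorname{tr}A<0$. Fast random rotations do it; see [3] for white noise.

*Single trajectories.* Additive noise prevents blow-up from each fixed starting point in various planar systems [22, 5, 13]. Multiplicative Itô noise does so for large classes of drifts [2]. Maurelli [20] constructed, for every drift of polynomial growth, a Stratonovich noise giving non-explosion from each fixed point and an invariant measure. Bagnara [6] treats SPDEs. These results do not control the flow. Maurelli expects his equation not to be strongly complete, and Leimbach and Scheutzow [17] proved that the complex polynomial systems of [13] are not.

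*Flows.* General criteria for strong completeness [18, 19] and synchronization [12] require growth, dissipativity or stability assumptions. Leimbach, Mattingly and Scheutzow [16] introduced noise-induced strong stabilization and gave the first example. They exhibited a planar family of explosive ODEs for which noise produces strong completeness and a weak attractor. Conversely, Chemnitz, Engel and Scheutzow [9] recently showed that additive noise can destroy strong completeness for a dissipative drift. To my knowledge, no general theorem on strong stabilization of explosive equations was known.

### 1.3 New results

**Theorem 1 (arbitrary noise).** *For a vector field $b$ on $\mathbb R^d$, the following are equivalent.*

* *(a) $b$ is not compactly supported.*
* *(b) Some noise strongly stabilizes $b$.*
* *(c) There is a diffeomorphism $h$ of $\mathbb R^d$ such that, for every $\varepsilon\ne0$, the equation with scalar additive noise*
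$$dY_t=(h_*b)(Y_t)\,dt+\varepsilon\,\mathbf e\,dW_t,\qquad \mathbf e=(1,\dots,1),$$
*is strongly complete, maps $\mathbb R^d$ into a bounded set in any positive time, and has an attractor.*
* *(d) Some noise with $m=2$ ($m=1$ if $d=2$) synchronizes $b$.*

Thus every explosive ODE in dimension at least two can be strongly stabilized. The contrast between [16] and [17] was attributed in [16] to the phase portrait near the exploding trajectories. By (c), no feature of the phase portrait of an explosive equation is by itself an obstruction. Even $\dot z=z^2$ and $\dot x=|x|^2x$ are strongly stabilized by additive noise in suitable coordinates.

Incompressible noise, which includes additive noise and random rotations, cannot contract volume. Here there is a real obstruction. Consider the *inflow condition*

$$\text{every ball is contained in a bounded open set }\Omega\text{ with }\int_\Omega\operatorname{div}b<0. \tag{I}$$

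**Theorem 2 (incompressible noise).** *The following are equivalent.*

* *(a) $b$ satisfies (I).*
* *(b) Some incompressible noise strongly stabilizes $b$.*
* *(c) Some incompressible noise with $m=2$ ($m=1$ if $d=2$) synchronizes $b$.*

*Under (I), given $p$ and $\gamma$ with $0<\gamma<-\operatorname{div}b(p)/d$, the noise $\sigma$ in (c) can be chosen to vanish at $p$, and so that $\varepsilon\sigma$ strongly stabilizes $b$ for every $\varepsilon>0$ and synchronizes it at rate $\gamma$ for every $\varepsilon\ge1$.*

Condition (I) is easy to check. Put $I^\pm=\int_{\mathbb R^d}(\operatorname{div}b)^\pm$.

* It holds if $I^-=\infty$ or $I^->I^+$: add a large part of $\{\operatorname{div}b<0\}$ to the ball.
* It fails if $I^-<I^+$.
* If $I^-=I^+<\infty$, then $\int_\Omega\operatorname{div}b=-\int_{\Omega^c}\operatorname{div}b$, so (I) holds exactly when $\{\operatorname{div}b>0\}$ is unbounded.

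For $b(x)=Ax$, condition (I) reads $\operatorname{tr}A<0$.

**Theorem 3 (global nonlinear trace criterion).** *Let $b(p)=0$. Some noise vanishing at $p$ synchronizes $b$ if and only if $\operatorname{tr}Db(p)<0$ and $b$ is not compactly supported. It can be chosen incompressible if and only if $\operatorname{tr}Db(p)<0$ and (I) holds. In both cases all bounded sets converge to $p$ exponentially fast, almost surely, and the supremum of the attainable rates is $|\operatorname{tr}Db(p)|/d$.*

For polynomial equations the noise can usually be written down.

**Corollary 4.** *Let $b$ be polynomial, and suppose that the leading homogeneous part of $\operatorname{div}b$ takes a negative value. Let $J_1,\dots,J_m$ generate the Lie algebra $\mathfrak{so}(d)$. Then, in suitable affine coordinates, the noise $\sigma_k(x)=\varepsilon(1+|x|^2)^qJ_kx$ strongly stabilizes $b$ for all large $q$ and all $\varepsilon>0$.*

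*In particular, let $P$ be a complex polynomial and $\operatorname{Re}P'(p)<0$. Then, for all large $q$ and all $\varepsilon>0$,*
$$dZ=P(Z)\,dt+i\varepsilon(1+|Z-p|^2)^q(Z-p)\circ dW$$
*is strongly complete and has an attractor.*

Outside the borderline case $I^-=I^+<\infty$, the obstruction in Theorem 2 already affects single trajectories.

**Proposition 5.** *Let $I^-<I^+$ and let the noise be incompressible. For every $R$ there is a starting point whose solution, with positive probability, never visits $B_R$ after time $1$. In particular there is no weak attractor.*

In the existence statements the noise is chosen depending on $b$. We do not address the optimal parameter range for the fixed noise of [16].

### 1.4 Tools

We use standard facts about local flows [14, Chapter 4]: joint continuity, smooth dependence on initial values and parameters, the equation for the inverse flow, and the Itô–Wentzell and Liouville formulas.

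We also use the theorem of Crauel and Flandoli [10]. It says that a strongly complete equation has an attractor if some random compact set is *absorbing*: for each bounded $B$, almost surely, it contains $\varphi_{-t,0}(B)$ for all large $t$.

Strong stabilization is invariant under diffeomorphisms of $\mathbb R^d$.

Section 2 proves the necessary conditions, and Section 3 proves Theorem 1(c). Sections 4 and 5 treat rotational noise when the flux through spheres is negative. Section 6 reduces (I) to that case, and Section 7 assembles the proofs.

## 2. Obstructions

Suppose that $\sigma$ strongly stabilizes $b$. For $\rho>0$ put
$$S_t=\bigcup_{s\le t}\varphi_{s,t}(B_\rho).$$
These sets are open. They are almost surely bounded, by attraction and continuity. Their law does not depend on $t$, and $\varphi_{s,t}(S_s)\subset S_t$.

**Lemma 6.** *If some noise strongly stabilizes $b$, then $b$ is not compactly supported.*

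*Proof.* Suppose $\operatorname{supp}b\subset B_\rho$. Choose $x$ such that the event $\{x\notin S_0\cup\mathcal A\}$ has positive probability. Let $\widehat W_t=W_{-t}$, and let $Z$ solve
$$dZ=-b(Z)\,dt+\sum_k\sigma_k(Z)\circ d\widehat W^k,\qquad Z_0=x,$$
up to its lifetime $\zeta$. This is the equation of the inverse flow, so $\varphi_{-t,0}(Z_t)=x$ for $t<\zeta$.

On our event $Z$ never enters $B_\rho$, because $x\notin S_0$. Also $|Z_t|\to\infty$ as $t\uparrow\zeta$. This is clear if $\zeta<\infty$. If $\zeta=\infty$, a bounded sequence $Z_{t_i}$ with $t_i\to\infty$ would force $x\in\mathcal A$.

Until it meets $\operatorname{supp}b$, the process $Z$ solves (1) driven by the Brownian motion $\widehat W$. By uniqueness, the solution of (1) from $x$ tends to infinity with positive probability. But $\varphi_{0,t}(x)$ has the same law as $\varphi_{-t,0}(x)$, and these laws are tight. This is a contradiction. ∎

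Now let the noise be incompressible. Suppose that for some $R>0$ and $\alpha\ge0$,
$$\int_E\operatorname{div}b\ge\alpha\quad\text{for every bounded Borel set }E\supset B_R. \tag{3}$$

Call $[s,t]$ *short* if $|\varphi_{s,u}(x)-x|\le1$ for all $x\in\overline B_{R+1}$ and $u\in[s,t]$. In that case $\varphi_{s,u}(\overline B_{R+1})\supset B_R$: for $y\in B_R$, apply Brouwer's theorem to $x\mapsto x+y-\varphi_{s,u}(x)$.

For compact $E$ in the domain of the flow, Liouville's formula gives
$$\frac{d}{du}|\varphi_{s,u}E|=\int_{\varphi_{s,u}E}\operatorname{div}b.$$
By inner regularity, on a short interval we therefore have
$$|\varphi_{s,t}E|\ge|E|+\alpha(t-s) \tag{4}$$
for every Borel set $E\supset\overline B_{R+1}$ in the domain of $\varphi_{s,t}$.

**Lemma 7.** *If an incompressible noise strongly stabilizes $b$, then (I) holds.*

*Proof.* If (I) fails, outer regularity gives (3) with $\alpha=0$ and some $R$. Take any $\rho>R+1$ and $T>0$. Divide $[0,T]$, depending on $\omega$, into finitely many short intervals $[t_i,t_{i+1}]$. By (4),
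$$|S_{t_{i+1}}|\ge|\varphi_{t_i,t_{i+1}}S_{t_i}|\ge|S_{t_i}|.$$
The finite random variables $|S_T|$ and $|S_0|$ have the same law. Hence all these inequalities are almost surely equalities.

Smooth maps preserve null sets, so $S_T\setminus\varphi_{0,T}(S_0)$ is null. After a time shift, this shows that almost surely
$$B_\rho\subset\overline{\varphi_{-T,0}(S_{-T})}.$$
Choose a ball $B$ with $\mathbb P(S_0\subset B)\ge1/2$. For every $T$, we have $B_\rho\subset\overline{\varphi_{-T,0}(B)}$ with probability at least $1/2$. Letting $T\to\infty$ gives $\mathbb P(B_\rho\subset\mathcal A)\ge1/2$. Since $\rho$ is arbitrary, this contradicts the compactness of $\mathcal A$. ∎

*Proof of Proposition 5.* We may enlarge $R$ so that (3) holds with $\alpha>0$. Put $\tau_0=0$, and let $\tau_{n+1}$ be the largest $t\le\tau_n+1$ such that $[\tau_n,t]$ is short. These are stopping times with positive i.i.d. increments. The partially defined maps $f_n=\varphi_{\tau_{n-1},\tau_n}$ are also i.i.d.

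Let $K=\overline B_{R+2}$ and $\rho>R+2$. Let $V$ be the set of $x\in B_\rho$ whose orbit $x,f_1x,f_2f_1x,\dots$ meets $K$ before it leaves $B_\rho$ or explodes. Define $V'$ in the same way from $f_2,f_3,\dots$, and put $E=B_\rho\cap f_1^{-1}V'$. Then $V=K\cup E$ and $E\supset\overline B_{R+1}$. By (4),
$$|V'|\ge|E|+\alpha\tau_1=|V|-|K\setminus E|+\alpha\tau_1 .$$
Since $\mathbb E|V|=\mathbb E|V'|<\infty$, we get $\mathbb E|K\setminus E|\ge\alpha\,\mathbb E\tau_1>0$.

As $\rho\uparrow\infty$, the set $K\setminus E$ decreases to the set of points of $K$ whose orbit never returns to $K$. By Fubini's theorem, some $x\in K$ has this property with positive probability.

Suppose its solution satisfies $X_t\in B_R$ with $t\in[\tau_n,\tau_{n+1}]$. Shortness and injectivity of the flow give $X_{\tau_n}\in\overline B_{R+1}\subset K$. So on the event of no return, the solution avoids $B_R$ after time $\tau_1\le1$.

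Finally, if a weak attractor existed, there would be a ball that every solution visits with probability at least $1/2$. By the Markov property and Lévy's zero–one law, every solution would almost surely visit it at arbitrarily large times. We have just excluded this. ∎

## 3. Scalar additive noise

We prove (a)⇒(c) in Theorem 1. We choose coordinates in which $b$ points strongly inward outside thin neighbourhoods of a grid of hyperplanes. Brownian motion then prevents every solution from spending much time near the grid. Averaging of this kind, uniform over Lipschitz perturbations of the path, goes back to Davie [11]; see also [8].

For $n\in\mathbb Z^d$ let $C_n=n+[-\frac12,\frac12]^d$.

**Step 1. We may assume $b(n)=-n$ for all $n\ne0$.**

The set $\{b\ne0\}$ is unbounded, so it contains points $p_i$ with $0<|p_1|<|p_2|<\dots\to\infty$. Choose one interior point in each cube $C_n$, $n\neq0$, so that the chosen points have distinct norms. List them as $q_1,q_2,\dots$ by increasing norm.

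There is a diffeomorphism $x\mapsto\psi(|x|)g(|x|)x/|x|$ taking each $p_i$ to $q_i$. Here $\psi$ is an increasing diffeomorphism of $[0,\infty)$, $g$ is a smooth path in $SO(d)$, and both equal the identity near $0$.

Next apply diffeomorphisms supported inside the cubes, moving each $q_i$ to the centre of its cube with a prescribed derivative in $GL^+(d)$. This group acts transitively on nonzero vectors, which proves the claim.

**Step 2. Magnification.**

For $n\ne0$ choose $\lambda_n\ge4|n|$ such that $|b+n|\le1$ on $n+\lambda_n^{-1}C_0$. The numbers $\eta_n\in(0,\frac14)$ will be fixed below.

Take a norm $N$, smooth away from $0$, whose closed unit ball $K_n$ satisfies
$$[-\tfrac12+\eta_n,\tfrac12-\eta_n]^d\subset K_n\subset\operatorname{int}C_0 .$$
Choose $t_1>1$ with $t_1K_n\subset\operatorname{int}C_0$. Choose a smooth function $\psi$ with $0<\psi'\le\lambda_n$, such that $\psi(t)=\lambda_nt$ for $t\le1/\lambda_n$ and $\psi(t)=t$ for $t\ge t_1$. On $C_n$ put
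$$f(n+x)=n+\frac{\psi(N(x))}{N(x)}\,x,$$
and put $f=\mathrm{id}$ on $C_0$. This defines a diffeomorphism of $\mathbb R^d$ preserving each cube.

Since $|\nabla N|\le4$ and $|x|\le\frac12\sqrt d\,N(x)$, we have $\|Df\|\le(1+2\sqrt d)\lambda_n$ on $C_n$. This bound does not depend on $\eta_n$.

Let $\beta=f_*b$ and $\Gamma_n=C_n\setminus(n+K_n)$. There are numbers $M_n\ge4|n|^2$, independent of all the $\eta$'s, such that
$$|\beta|\le M_n\ \text{ on }\overline B_{2|n|},\qquad|\beta+\lambda_nn|\le\lambda_n\ \text{ on }C_n\setminus\Gamma_n. \tag{5}$$
Now choose the $\eta_n$ so that $\sum_{n\ne0}M_n^2\eta_n^{1/3}\le1$. In particular $M_n\eta_n\le1$.

**Step 3. A pathwise estimate.**

Fix $\varepsilon\ne0$ and an integer $T\ge1$. Brownian local time is jointly locally Hölder continuous of every order below $1/2$ (Trotter's theorem [21, Chapter 6]). Hence, almost surely, there is $H<\infty$ such that
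$$|\{t\in I:\varepsilon W_t\in J\}|\le H|I|^{1/3}|J| \tag{6}$$
for all intervals $I\subset[-T,T]$ and $J\subset\mathbb R$. Fix such a path, and put $K=\sqrt d\,(1+\sup_{[-T,T]}|\varepsilon W|)$.

Let $Y$ be any solution of $dY=\beta(Y)\,dt+\varepsilon\mathbf e\,dW$ on a subinterval of $[-T,T]$ starting at time $s$. Put $Z=Y-\varepsilon\mathbf eW$, so that $\dot Z=\beta(Y)$. If $Y_t\in C_n$, then $|Z_t-n|\le K$.

Suppose $|Z_t|\ge10K$ and $Y_t\in C_n$. Then $|n|\ge9K$, and $|Y_t|,|Z_t|\le2|n|$. There are two cases.

* If $Y_t\notin\Gamma_n$, then (5) gives $|\dot Z+\lambda_nZ|\le\lambda_n(1+K)\le\lambda_n|Z|/2$. Therefore $\frac d{dt}|Z|\le-\lambda_n|Z|/2\le-|Z|^2$.
* If $Y_t\in\Gamma_n$, then $\frac d{dt}|Z|\le M_n\le-|Z|^2+2M_n$.

Thus, whenever $|Z_t|\ge10K$,
$$\frac d{dt}|Z_t|\le-|Z_t|^2+u(t),\qquad u(t)=\sum_{|n|\ge9K}2M_n\mathbf 1_{\{Y_t\in\Gamma_n\}} . \tag{7}$$

To bound $\int u$, fix $n$ with $|n|\ge9K$. Cover the time interval of $Y$ by at most $3T/\eta_n$ subintervals $I$ of length at most $\eta_n$.

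Suppose $Y_{t_0}\in\Gamma_n$ for some $t_0\in I$. As long as $|Z_t-Z_{t_0}|\le2$, we have $|Y_t|\le|n|+2K+2\le2|n|$. So (5) gives $|Z_t-Z_{t_0}|\le M_n\eta_n\le1$ throughout $I$.

Every $y\in\Gamma_n$ has a coordinate $y_i$ within $\eta_n$ of $n_i\pm\frac12$. For $t\in I$, the condition $Y_t\in\Gamma_n$ therefore confines $\varepsilon W_t$ to $2d$ fixed intervals of length $4M_n\eta_n$. By (6), the total time spent in $\Gamma_n$ is at most $24\,dTH\,M_n\eta_n^{1/3}$. Hence $\int u\le48\,dTH$, for every solution.

By (7), the function $v(t)=|Z_t|-\int_s^tu$ satisfies $\dot v\le-v^2$ whenever $v\ge10K$. Therefore
$$|Z_t|\le48\,dTH+\max\Big\{10K,\ \frac{|Z_s|}{1+(t-s)|Z_s|}\Big\}.$$
No solution explodes, and $\varphi_{s,t}(\mathbb R^d)$ is bounded for $t>s$. The closure of $\varphi_{-1,0}(\mathbb R^d)$ is a compact absorbing set, so an attractor exists. ∎

## 4. Uniform averaging on the rotation group

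Fix generators $J_1,\dots,J_m$ of the Lie algebra $\mathfrak{so}(d)$. One generator suffices for $d=2$. Two suffice for $d\ge3$, as for every semisimple Lie algebra [15].

Equip $G=SO(d)$ with the operator-norm distance and the Haar probability measure $dg$. Let $g^\lambda_{s,t}\in G$ solve
$$d_tg^\lambda_{s,t}=\lambda\sum_kJ_kg^\lambda_{s,t}\circ dW^k_t,\qquad g^\lambda_{s,s}=\mathrm{Id}.$$
It is smooth in $\lambda$. For $\lambda\ge1$ put $\delta(\lambda)=\lambda^{-7/4}$ and
$$\mathcal E(s,\lambda)=\sup_{\operatorname{Lip}u\le1}\Big|\frac1{\delta(\lambda)}\int_s^{s+\delta(\lambda)}u(g^\lambda_{s,t})\,dt-\int_Gu\,dg\Big|.$$

**Lemma 8.** *There are $c\in(0,\frac14]$ and a random variable $\Lambda\ge1$ with finite moments of all orders such that the following hold almost surely. For all $s\in[0,1]$ and $\lambda\ge\Lambda$,*
$$\|\partial_\mu g^\mu_{s,t}\|\le\lambda^{-1/2}\qquad\big(\mu\in[\lambda/2,2\lambda],\ t\in[s,s+\delta(\lambda)]\big), \tag{8}$$
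$$\mathcal E(s,\lambda)\le\lambda^{-c}. \tag{9}$$
*Moreover,*
$$\|\partial_\mu^jg^\mu_{0,t}\|\le\Lambda(1+\mu)\qquad(j=1,2,\ \mu\ge0,\ t\in[0,1]). \tag{10}$$

*Proof.* **Derivatives.** Write $g_t=g^\mu_{0,t}$ and $H_t=g_t^{-1}\partial_\mu g_t$. Then
$$H_t=\sum_k\int_0^tg_v^{-1}J_kg_v\,dW^k_v .$$
The Stratonovich correction vanishes because it involves only $[J_k,J_k]$. Also $\partial_\mu(g^{-1}J_kg)=[g^{-1}J_kg,H]$.

The Burkholder–Davis–Gundy inequality and induction on $j$ give
$$\|\partial_\mu^j(H_t-H_s)\|_{L^p}\le C_{j,p}|t-s|^{1/2}\qquad(s,t\in[0,2]),$$
uniformly in $\mu$. Since $\sup_{[i,i+1]}|f|\le\int_i^{i+1}(|f|+|f'|)$, the same bound holds for the supremum over $\mu\in[i,i+1]$.

Let $\Xi_i$ be the $\frac13$-Hölder constant of $t\mapsto H_t$, viewed as a map from $[0,2]$ to $C^1([i,i+1])$. By Kolmogorov's criterion, each moment of $\Xi_i$ is bounded uniformly in $i$. Hence
$$\Xi=1+\sup_{i\ge0}(1+i)^{-1/24}\,\Xi_i$$
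has all moments.

From $\partial_\mu g^\mu_{s,t}=g_t(H_t-H_s)g_s^{-1}$ we get
$$\|\partial_\mu g^\mu_{s,t}\|\le\Xi\,(1+\mu)^{1/24}|t-s|^{1/3}.$$
This gives (8) for $\lambda\ge3\Xi^{24}$. Since $\partial_\mu^2g=g(H^2+\partial_\mu H)$, (10) holds as soon as $\Lambda\ge2\Xi^2$.

**Equidistribution for one pair $(s,\lambda)$.** By Hörmander's theorem and the support theorem, $g^1_{0,t}$ has a smooth positive density on $G$ for $t>0$. Doeblin's argument shows that its semigroup $P_t$ converges to Haar measure exponentially fast in total variation, uniformly in the starting point.

Let $u$ be Borel, with $|u|\le1$ and mean zero. Then $\chi=\int_0^\infty P_tu\,dt$ is bounded by a constant. The martingale $\chi(g^1_{0,t})+\int_0^tu(g^1_{0,v})\,dv$ has bounded increments over unit intervals. By Azuma's inequality,
$$\Big\|\frac1N\int_0^Nu(g^1_{0,t})\,dt\Big\|_{L^p}\le C_pN^{-1/2}\qquad(N\ge1).$$

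By Brownian scaling, the interval in $\mathcal E(s,\lambda)$ corresponds to $N=\lambda^2\delta(\lambda)=\lambda^{1/4}$. Partition $G$ into $O(\eta^{-\dim G})$ cells of diameter at most $\eta$, and apply the last bound to their centred indicators. This gives
$$\|\mathcal E(s,\lambda)\|_{L^p}\le2\eta+C_p\,\eta^{-\dim G}\lambda^{-1/8}.$$
With $c=1/(16(\dim G+1))$ and $\eta=\lambda^{-2c}$, the right side is at most $C_p\lambda^{-2c}$.

**All pairs.** Right translations preserve the distance and the Haar measure. So $\mathcal E$ is unchanged if $g^\lambda_{s,t}$ is replaced by $g^\lambda_{0,t}$. It follows that $\mathcal E$ is $C\Xi i^2$-Lipschitz on $[0,1]\times[i,i+1]$ for $i\ge1$.

A grid of mesh $i^{-4}$ and Markov's inequality give, for large $i$ and every $p$,
$$\mathbb P\Big(\sup_{[0,1]\times[i,i+1]}\mathcal E>(i+1)^{-c}\Big)\le\mathbb P(\Xi>i)+C_p\,i^{8-cp}.$$
Let $i_*$ be the last index for which this event occurs, or $0$ if there is none. Then $i_*$ has all moments. Take $\Lambda=3\Xi^{24}+i_*+1$. ∎

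Call any pair $(s,\lambda)\in\mathbb R\times[1,\infty)$ **good** if (8) and (9) hold. Put $\Lambda_n=\Lambda\circ\theta_n$ and
$$\Lambda^*=6\sup_{n\le0}\Lambda_n^2\,(1+|n|)^{-1/2}.$$
This variable has all moments. If $\nu\ge\Lambda^*$, $n\le0$ and $1+|n|\le36\nu^2$, then $\Lambda_n\le\nu$. Hence
$$(s,\lambda)\text{ is good whenever }\lambda\ge\nu\ge\Lambda^*\text{ and }-32\nu^2\le s\le1. \tag{11}$$

## 5. Rotational noise

As in [4, 3] we use random rotations, but their speed now depends on the radius:
$$\sigma_k(x)=a(|x|)\,J_kx. \tag{12}$$
Here $a$ is positive, smooth and nondecreasing, and $x\mapsto a(|x|)$ is smooth. This noise is incompressible and preserves $|x|$.

Let $F(r)$ be the mean over $\partial B_r$ of the radial component $f(x)=\langle b(x),x\rangle/|x|$. By the divergence theorem,
$$F(r)=\frac1{\operatorname{area}(\partial B_r)}\int_{B_r}\operatorname{div}b .$$
Where $F(r)<0$, put
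$$Q(r)=60+r+\frac1r+\frac1{|F(r)|}+\sup_{B_{r+1}}\big(|b|+\|Db\|\big).$$
Let $L=6/c$, with $c$ from Lemma 8.

**Theorem 9.** *(i) Suppose that, for some $r_0>0$,*
$$F<0\ \text{ and }\ a\ge Q^L\ \text{ on }[r_0,\infty),\qquad|(1/a)'|\le1\ \text{ on }[r_0/2,\infty). \tag{13}$$
*Then the noise (12) strongly stabilizes $b$.*

*(ii) Suppose $F<0$ on $(0,\infty)$ and $0<\gamma<-\operatorname{div}b(0)/d$. There are $r_0\in(0,\frac14)$ and $\lambda_*<\infty$ with the following property. If $a$ satisfies (13), is constant and at least $\lambda_*$ on $[0,1]$, and has $|(1/a)''|\le1$, then (12) synchronizes $b$ at rate $\gamma$. Moreover, almost surely,*
$$\sup_{x\in B}a(|\varphi_{0,t}(x)|)=o(t)\quad\text{for every bounded }B. \tag{14}$$

We use the Doss–Sussmann transformation, which describes all solutions at once. The flow of the noise alone is $\Psi_{s,t}(y)=g_{s,t}^{a(|y|)}y$. The solutions of (1) after time $s$ are $X_t=\Psi_{s,t}(Y_t)$, where
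$$\dot Y_t=D\Psi_{s,t}(Y_t)^{-1}b(\Psi_{s,t}Y_t),\qquad Y_s=X_s. \tag{15}$$
Put $\rho_t=|X_t|=|Y_t|$, and let $g$ denote $g^\mu_{s,t}$ at $\mu=a(\rho_t)$. Since $g^{-1}\partial_\mu g$ is skew-symmetric, (15) gives, when $\rho_t>0$,
$$\dot\rho=f(X),\qquad\dot Y=g^{-1}b(X)-a'(\rho)\,\dot\rho\;g^{-1}(\partial_\mu g)\,Y. \tag{16}$$

### 5.1 Descent of the radius

Assume (13). For $r\ge r_0$ put $r^+=r+1/(2a(r))$. The map $r\mapsto r^+$ is increasing, and $a(r^+)\le2a(r)$.

**Lemma 10.** *Let $X$ be any solution with $r=\rho_s\ge r_0$. Put $\lambda=a(r)$ and $\delta=\delta(\lambda)$. If $(s,\lambda)$ is good, then $X$ exists on $[s,s+\delta]$, satisfies $\rho\le r^+$ there, and*
$$\rho_{s+\delta}\le r-\delta/\lambda .$$

*Proof.* Write $Q=Q(r)$, so that $60\le Q\le\lambda^{c/6}$. As long as $\rho\le r+1$, we have $|\dot\rho|\le Q$. Hence, on the whole interval,
$$|\rho_t-r|\le Q\delta\le\frac1{2\lambda}\le\min\{1/2,\,r/2\}.$$
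This proves existence and the bound $\rho\le r^+$. For radii in this range, (13) gives $\lambda/2\le a\le2\lambda$ and $a'\le a^2\le4\lambda^2$.

By (16) and (8), $|\dot Y|\le Q+4Q^2\lambda^{3/2}\le5Q^2\lambda^{3/2}$. Therefore
$$|Y_t-X_s|\le5Q^2\lambda^{-1/4}.$$
Also by (8),
$$\|g_{s,t}^{a(\rho_t)}-g^\lambda_{s,t}\|\le\lambda^{-1/2}\cdot4\lambda^2\cdot Q\delta=4Q\lambda^{-1/4}.$$
Together these give
$$|X_t-g^\lambda_{s,t}X_s|\le9Q^2\lambda^{-1/4}.$$

For $|y|=r$ and $0<|x|\le r+1$ we have $|f(x)-f(y)|\le(Q+2Q/r)|x-y|\le3Q^2|x-y|$. The function $g\mapsto f(gX_s)$ is thus $3Q^3$-Lipschitz, and its Haar mean is $F(r)\le-1/Q$. By (9),
$$\frac{\rho_{s+\delta}-r}{\delta}\le-\frac1Q+3Q^3\lambda^{-c}+27Q^4\lambda^{-1/4}\le-\frac1Q+\frac{30}{Q^2}\le-\frac1{2Q}\le-\frac1\lambda .\qquad∎$$

**Lemma 11.** *Let $r_0\le R\le R'$ and $I=[t_0,t_1]$. Suppose all pairs $(s,\lambda)$ with $s\in I$ and $\lambda\ge a(R)$ are good. Then every solution with $\rho_{t_0}\le R'$ exists on $I$ and satisfies $\rho\le(R')^+$ there. It satisfies $\rho_t\le R^+$ for all $t\in I$ with $t\ge t_0+a(R')^2$.*

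*Proof.* If the current radius is at least $R$, advance by one step of Lemma 10. Otherwise wait until the radius reaches $R$. Repeat.

Each step starts at a radius at most $R'$, so it has length at least $\delta(a(R'))$. The procedure therefore covers $I$, and $\rho\le(R')^+$ throughout.

A step of length $\delta$ lowers the radius by at least $\delta/a(R')$. The initial run of steps starting above $R$ thus lasts at most $R'a(R')\le a(R')^2$. Every later step starts at radius exactly $R$. ∎

### 5.2 Proof of Theorem 9(i)

On any bounded time interval, all sufficiently large $\lambda$ are good. Since $a(R)\to\infty$, Lemma 11 with $R=R'$ large gives strong completeness.

To find an absorbing set we descend through dyadic levels, as in [16]. Let $\lambda_0=a(r_0)$. For $\nu\ge\lambda_0$ put
$$R(\nu)=\min\{r\ge r_0:a(r)=\nu\},\qquad S(\nu)=R(\nu)^+ .$$
Then $a(S(\nu))\le2\nu$, $S(\lambda_0)\le2r_0$, and $R(\nu)\to\infty$ as $\nu\to\infty$. Define
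$$\nu_0=\max\{\lambda_0,\Lambda^*\},\qquad\nu_j=2^j\nu_0,\qquad t_j=-8\nu_j^2 .$$
By (11), every $\lambda\ge\nu_j$ is good at all times in $[t_{j+1},1]$.

Apply Lemma 11 with $R=R(\nu_j)$ and $R'=S(\nu_{j+1})$. Since $a(R')^2\le16\nu_j^2\le t_j-t_{j+1}$, we obtain
$$\rho_{t_{j+1}}\le S(\nu_{j+1})\quad\Longrightarrow\quad\rho\le S(\nu_j)\ \text{ on }[t_j,1]. \tag{17}$$

Given a bounded set $B$, choose a deterministic $k$ with $B\subset B_{R(2^k\lambda_0)}$. Consider a solution starting in $B$ at a time $s\le t_k$. Then $s\in[t_{j+1},t_j]$ for some $j\ge k$. Lemma 11 with $R=R'=R(\nu_j)$ gives $\rho\le S(\nu_j)$ on $[s,1]$. Iterating (17),
$$\varphi_{s,t}(B)\subset\overline B_{S(\nu_0)}\qquad\text{for all }s\le-8\cdot4^k\nu_0^2\text{ and }t\in[0,1]. \tag{18}$$
So $\overline B_{S(\nu_0)}$ is absorbing, and an attractor exists. ∎

### 5.3 Proof of Theorem 9(ii)

Let $A=Db(0)$, $\kappa=-\operatorname{tr}A/d$ and $\eta=(\kappa-\gamma)/2$. Choose $r_0<\frac14$ with $\|Db-A\|\le\eta$ on $\overline B_{2r_0}$. Below, the constants $C$ and $K$ do not depend on $a$. Neither does $\Lambda^*$.

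Consider any solution $X_t=\varphi_{0,t}(x)$ that stays in $\overline B_{S(\nu_0)}$ for $t\in[0,1]$.

**Case $\Lambda^*\le\lambda_0$.** The solution stays in $\overline B_{2r_0}\subset B_1$, where $a=\lambda_0$. Put $g_t=g^{\lambda_0}_{0,t}$, and for a unit vector $v$ put $V_t=g_t^{-1}D\varphi_{0,t}(x)v$. Then $\dot V=g^{-1}Db(X)\,gV$. With $z=V/|V|$ we have $|\dot z|\le C$ and
$$\frac d{dt}\log|V_t|\le\langle Ag_tz_t,g_tz_t\rangle+\eta .$$

Divide $[0,1]$ into intervals $[s,s+\delta(\lambda_0)]$ and one shorter remainder. On each full interval replace $z_t$ by $z_s$. This changes the right side by $O(\delta(\lambda_0))$.

For every unit vector $w$, the function $g\mapsto\langle Agw,gw\rangle$ is $C$-Lipschitz and has Haar mean $-\kappa$. Applying (9) with $w=g_sz_s$ gives
$$\log\|D\varphi_{0,1}(x)\|\le-\kappa+\eta+C\lambda_0^{-c}.$$
Also $\log\|D\varphi_{0,t}(x)\|\le C$ for $t\le1$.

**Case $\Lambda^*>\lambda_0$.** Now $\nu_0=\Lambda^*$. On $\overline B_{S(\nu_0)}$, each of $|y|$, $|b|$, $\|Db\|$ and $a$ is at most $2\Lambda^*$. Further, $a'\le a^2$ and $|a''|\le3a^3$, and both derivatives vanish on $[0,1]$.

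By (10), the maps $\Psi_{0,t}$ and $\Psi_{0,t}^{-1}$, $t\le1$, therefore have $C^2$ norms on this ball bounded by a fixed polynomial in $\Lambda^*$. The same then holds for the derivative of the vector field in (15). By Gronwall's inequality,
$$\log\|D\varphi_{0,t}(x)\|\le C(\Lambda^*)^K\qquad(t\le1).$$

**Conclusion.** In both cases $\log\|D\varphi_{0,t}(x)\|\le C(\Lambda^*)^K$ for $t\le1$, and $\log\|D\varphi_{0,1}(x)\|\le\ell$, where
$$\ell=(-\kappa+\eta+C\lambda_0^{-c})\mathbf 1_{\{\Lambda^*\le\lambda_0\}}+C(\Lambda^*)^K\mathbf 1_{\{\Lambda^*>\lambda_0\}} .$$
As $\lambda_0\to\infty$, we have $\mathbb E\ell\to-\kappa+\eta<-\gamma$. Choose $\lambda_*$ so that $\mathbb E\ell\le-\gamma$ whenever $\lambda_0\ge\lambda_*$.

By the Borel–Cantelli lemma, every power of $\nu_0\circ\theta_n$ is almost surely $o(n)$. Apply (18) to $\theta_n\omega$ with $s=-n$. For each bounded $B$ and all large $n$, this gives
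$$\varphi_{0,t}(B)\subset\overline B_{S(\nu_0\circ\theta_n)}\qquad(t\in[n,n+1]).$$
This proves (14). By the chain rule, for $t\in[N,N+1]$,
$$\log\sup_{x\in B}\|D\varphi_{0,t}(x)\|\le\sum_{n=0}^{N-1}\ell\circ\theta_n+o(N).$$
Birkhoff's ergodic theorem now gives (2). ∎

## 6. Rearranging the divergence

The next lemma is a classical approximation by permutations of cubes; compare [1, 7]. We include a proof.

**Lemma 12.** *Let $U\subset\mathbb R^d$ be bounded, open and connected. Let $(E_i)$ and $(E_i')$ be finite measurable partitions of $U$ with $|E_i|=|E_i'|$, and let $\varepsilon>0$. There is a volume-preserving diffeomorphism $k$, compactly supported in $U$, with $|k(E_i)\,\triangle\,E_i'|<\varepsilon$ for all $i$.*

*Proof.* First consider two congruent cubes with a common face. Shrink each about its centre by the same factor, slightly below $1$. We claim that the shrunken cubes can be exchanged by a volume-preserving diffeomorphism supported in the interior of the union of the original cubes.

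Write this union as $P\times P'$, where $P=[-1,1]\times[-\frac12,\frac12]$ and $P'=[-\frac12,\frac12]^{d-2}$. Choose a norm $N$ on $\mathbb R^2$, smooth away from $0$, such that $\{N\le1\}\subset\operatorname{int}P$ and $N<1$ on the projections of the shrunken cubes.

The Hamiltonian flow $\Phi$ of $N^2$ on $\mathbb R^2\setminus\{0\}$ commutes with multiplication by every nonzero real number. So all its orbits have the same period $T$, and $\Phi_{T/2}=-\mathrm{id}$.

Take a smooth $\chi$ with compact support in $(0,1)\times\operatorname{int}P'$, such that $\chi(N(z),w)=1$ on the shrunken cubes. The map
$$(z,w)\mapsto\big(\Phi_{\chi(N(z),w)T/2}(z),\,w\big)$$
exchanges them. It preserves volume, because for fixed $w$ it is the time-one map of a Hamiltonian that is a function of $N$. This proves the claim.

Now take a connected compact subset of $U$ of nearly full measure. The closed cubes of a fine grid that meet it lie in $U$, and they form a family connected through common faces. Transpositions of adjacent cubes generate all permutations of this family. So every permutation is realized on the shrunken cubes.

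By regularity of Lebesgue measure, if the grid is fine enough, the family has two partitions whose unions approximate $(E_i)$ and $(E_i')$ in measure. After reassigning a small proportion of the cubes, corresponding classes have equal cardinality. A permutation matching the classes gives $k$. ∎

**Proposition 13.** *Suppose $b$ satisfies (I) and $\operatorname{div}b(p)<0$. There is a volume-preserving diffeomorphism $h$ of $\mathbb R^d$ with $h(0)=p$ and*
$$\int_{B_r}(\operatorname{div}b)\circ h<0\qquad\text{for every }r>0 .$$

*Proof.* We construct volume-preserving diffeomorphisms $h_n$ and radii $\rho_n\uparrow\infty$ such that the inequality holds for $h_n$ and $0<r\le\rho_n$, and
$$h_{n+1}=h_n\ \text{ on }B_{\rho_n},\qquad h_{n+1}(B_{\rho_{n+1}})\supset B_n .$$
The limit $h$ is then an injective local diffeomorphism, and the last inclusion makes it surjective.

Start with $h_0(x)=x+p$ and a small $\rho_0$. Given $h_n$ and $\rho_n$, put $u=(\operatorname{div}b)\circ h_n$. Choose $R>\rho_n+1$ with $h_n(B_R)\supset B_n$.

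**One larger ball with negative integral.** By (I) and a change of variables, there is a bounded open set $\Omega\supset\overline B_R$ with $\int_\Omega u<0$. Define $\rho_{n+1}>R$ by $|B_{\rho_{n+1}}|=|\Omega|$.

Apply Lemma 12 in a large annulus with inner radius $R$. We obtain $k$, equal to the identity on $\overline B_R$, such that $k(B_{\rho_{n+1}})$ is as close to $\Omega$ in measure as we wish. We may thus assume that $v=u\circ k$ has negative integral over $B_{\rho_{n+1}}$.

**The intermediate radii.** Cut the annulus $U=\{\rho_n<|x|<\rho_{n+1}\}$ into concentric shells $E_1,\dots,E_N$ of equal volume, numbered outwards. Let $E_1',\dots,E_N'$ be the same shells, ordered by increasing integral of $v$. The sequence
$$s_j=\int_{B_{\rho_n}}v+\sum_{i\le j}\int_{E_i'}v\qquad(0\le j\le N)$$
is convex. Hence $s_j\le\max\{s_0,s_N\}$, and this bound is negative and independent of $N$.

Let $k'$ be given by Lemma 12 for these two partitions of $U$. For $\rho_n\le r\le\rho_{n+1}$, the integral $\int_{B_r}v\circ k'$ differs from some $s_j$ by at most $(|U|/N+N\varepsilon)\sup_U|v|$. It is therefore negative if we choose first $N$ large and then $\varepsilon$ small.

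Put $h_{n+1}=h_n\circ k\circ k'$. Both $k$ and $k'$ are the identity on $B_{\rho_n}$. Moreover,
$$h_{n+1}(B_{\rho_{n+1}})=h_n\big(k(B_{\rho_{n+1}})\big)\supset h_n(B_R)\supset B_n.\qquad∎$$

## 7. Proofs of the main results

**Lemma 14.** *Let $h$ be any diffeomorphism of $\mathbb R^d$, and let $\tilde b=(h^{-1})_*b$. Suppose that $\int_{B_r}\operatorname{div}\tilde b<0$ for all $r>0$, and that $0<\gamma<-\operatorname{div}\tilde b(0)/d$. There is a function $a$ such that, with $\sigma_k=h_*\big(a(|x|)J_kx\big)$, the noise $\varepsilon\sigma$ strongly stabilizes $b$ for all $\varepsilon>0$ and synchronizes it at rate $\gamma$ for all $\varepsilon\ge1$.*

*Proof.* Take $Q$, $r_0$ and $\lambda_*$ from Theorem 9(ii), applied to $\tilde b$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
$$\frac1{a(r)}=\sum_{i\ge1}\alpha_i\,\chi(r-i).$$
If the $\alpha_i>0$ are small and decrease fast enough, then $a$ has the following properties.

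* It is nondecreasing, and it is constant and at least $\lambda_*$ on $[0,1]$.
* The first two derivatives of $1/a$ are bounded by $1$ in absolute value and tend to $0$.
* We have $a\ge Q^{L+1}$ on $[r_0,\infty)$, and $a(|y|)\ge\|Dh(y)\|$ for all $y$.

For every $\varepsilon>0$, the function $\varepsilon a$ satisfies (13) with a possibly larger $r_0$. So Theorem 9(i) applies.

For $\varepsilon\ge1$, Theorem 9(ii) applies. Let $\tilde\varphi$ be the resulting flow. The flow of (1) is $h\circ\tilde\varphi\circ h^{-1}$. By (14), $\|Dh\|$ is $o(t)$ on $\tilde\varphi_{0,t}(h^{-1}B)$ for every bounded $B$. Hence (2) is preserved. ∎

*Proof of Theorem 2.* Clearly (c) implies (b), and (b) implies (a) by Lemma 7.

Assume (a). Then $\operatorname{div}b$ is negative somewhere. For any $p$ with $\operatorname{div}b(p)<0$, take $h$ from Proposition 13. Since $h$ preserves volume, $\operatorname{div}\tilde b=(\operatorname{div}b)\circ h$, so Lemma 14 applies. The resulting noise is incompressible and vanishes at $p$. This proves (c) and the final statement. ∎

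*Proof of Theorem 1.* Section 3 gives (a)⇒(c). Each of (c) and (d) implies (b), and Lemma 6 gives (b)⇒(a).

It remains to show (c)⇒(d). Additive noise is incompressible, so $h_*b$ satisfies (I) by Lemma 7. Apply Proposition 13 to $h_*b$, obtaining a diffeomorphism $k$. Then apply Lemma 14 to $b$ and the diffeomorphism $h^{-1}\circ k$. ∎

*Proof of Theorem 3.* The divergence of a vector field at an equilibrium does not depend on the coordinates. So if $\operatorname{tr}Db(p)<0$, both constructions above can be centred at $p$. They give a noise vanishing at $p$ and any rate $\gamma<|\operatorname{tr}Db(p)|/d$. Since $p$ is fixed by the flow, (2) implies exponential convergence of bounded sets to $p$.

Conversely, if the noise vanishes at $p$, then
$$\det D\varphi_{0,t}(p)=\exp\Big(t\operatorname{tr}Db(p)+\sum_k\operatorname{div}\sigma_k(p)\,W_t^k\Big).$$
So (2) forces $\operatorname{tr}Db(p)\le-d\gamma$. The conditions at infinity are necessary by Lemmas 6 and 7. ∎

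*Proof of Corollary 4.* Write $u=\operatorname{div}b=u_n+u_{n-1}+\dots$ as a sum of homogeneous parts. Choose a unit vector $v$ with $u_n(v)<0$. Let $T$ be the linear map that fixes $v$ and multiplies $v^\perp$ by a small $\eta>0$. In the coordinates $x=\tau v+Ty$, the divergence is $u(\tau v+Ty)$. Let $\xi$ be uniformly distributed on the unit sphere.

If $n$ is even, take $\tau=0$. As $\eta\to0$,
$$\mathbb E\,u_n(T\xi)\to u_n(v)\,\mathbb E\langle\xi,v\rangle^n<0 .$$

If $n$ is odd, the part of degree $n$ has spherical mean zero. The part of degree $n-1$ has mean
$$\tau\,\mathbb E(\partial_vu_n)(T\xi)+\mathbb E\,u_{n-1}(T\xi).$$
As $\eta\to0$, the coefficient of $\tau$ tends to $n\,u_n(v)\,\mathbb E\langle\xi,v\rangle^{n-1}<0$. Take $\eta$ small and then $\tau$ large.

In both cases, in the new coordinates, $F$ is a polynomial in $r$ with negative leading coefficient. So $Q$ grows at most polynomially. For large $q$ and every $\varepsilon>0$, the function $a(r)=\varepsilon(1+r^2)^q$ satisfies (13) for some $r_0$, and Theorem 9(i) applies.

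For a complex polynomial $P$, the divergence $2\operatorname{Re}P'$ is harmonic. In coordinates centred at $p$, the mean value property gives $F(r)=r\operatorname{Re}P'(p)<0$, and the same argument applies. ∎
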